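\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\myproof}{\noindent{\bf Proof.}\quad}
\newcommand{\myendproof}{\hspace*{\fill}{\bf\small Q.E.D.}\vspace{10pt}}

\begin{document}

\begin{center}
{\bf\large INSTABILITY OF THE RADIAL EXCITED STATES\\ OF THE HARTREE ATOM}
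\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the time-dependent Hartree equation for a neutral atom or a positive
ion. For every value of the electronic charge it has infinitely many radial
excited states. We prove that, up to scaling and phase, all but finitely many
members of this entire family are linearly and orbitally unstable. There is no
smallness assumption, and no spectral or Fermi golden rule hypothesis. The
growing mode is an Auger mode: it has negative energy and is coupled to the
continuous spectrum. For each unstable state we also construct a solution
which leaves it at an exponential rate.
\end{abstract}

\section{Introduction}

Consider the Hartree equation for an atom with nuclear charge $Z>0$,
\begin{equation}\label{Hartree}
i\partial_t\psi=\Big(-\Delta-\frac Z{|x|}\Big)\psi
+\Big(\frac1{|x|}*|\psi|^2\Big)\psi,\qquad x\in\R^3 .
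\end{equation}
It is globally well posed in $H^1(\R^3)$, and it conserves the energy and the
electronic charge $N=\int|\psi|^2$, see \cite{CG}. We always assume
$0<N\le Z$. Our aim is to decide whether the radial excited states of
\eqref{Hartree} are stable.

The scaling $\psi\to s^2\psi(s^2t,sx)$ multiplies both $Z$ and $N$ by $s$, so we
fix $Z=2$. For radial functions we write $\psi=u(t,r)/(\sqrt{4\pi}\,r)$ with
$u\in H^1_0(0,\infty)$. Then \eqref{Hartree} becomes
\begin{equation}\label{radial}
i\partial_tu=H_0u+G(|u|^2)u,\qquad H_0=-\partial_r^2-\frac2r,\qquad
G(\rho)(r)=\int_0^\infty\frac{\rho(s)\,ds}{\max(r,s)} .
\end{equation}
The operator $H_0$ has domain $\cD=H^2\cap H^1_0(0,\infty)$ and eigenvalues
$-1/n^2$, $n\ge1$. By a {\it bound state} we mean a solution $f\in\cD$ of
\begin{equation}\label{bound}
H_0f+G(f^2)f=Ef,\qquad 0<N=\int_0^\infty f^2\,dr\le2 .
\end{equation}
After removing a constant phase, $f$ is real and $f'(0)>0$. We let $n-1$ be the
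number of its zeros in $(0,\infty)$, and call $f$ an {\it excited state} if
$n\ge2$.

For each $N\in(0,2]$ there are infinitely many excited states. This goes back
to Wolkowisky \cite{W}, Stuart \cite{St} and Lions \cite{L}; see \cite{CoG} for
their role as solitary waves of the Maxwell--Schr\"odinger system. The ground
state minimizes the energy at fixed $N$, and is orbitally stable by the work of
Cazenave and Lions \cite{CL}. Lenzmann and Lewin \cite{LL} conjectured that the
stationary states attract every solution in the weak topology. It is then
natural to ask which of them are stable. To our knowledge this has not been
decided for any radial excited state of \eqref{Hartree}.

To linearize, put $u=e^{-iEt}(f+v)$ and
\begin{equation}\label{HK}
H=H_0+G(f^2)-E,\qquad KP=f\,G(fP).
\end{equation}
To first order, $i\partial_tv=Hv+K(v+\bar v)$. We say that $\om\in\C$ is an
{\it eigenvalue} of $f$ if there is a nonzero pair $(U,V)\in\cD^2$ with
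\begin{equation}\label{eig}
(H-\om)U=-KP,\qquad (H+\om)V=-KP,\qquad P=U+V .
\end{equation}
Then $v=Ue^{-i\om t}+\overline{Ve^{-i\om t}}$ solves the linearized equation. It
grows exponentially if $\Im\om>0$.

The index criteria of \cite{G1,GSS} detect purely imaginary $\om$, for instance
when the Morse indices of $H$ and $H+2K$ differ sufficiently. For small $N$
both indices equal $n-1$, and these criteria give nothing. For a related
Schr\"odinger--Poisson equation, Marzuola, Raynor and Simpson \cite{MRS} also
found the index test inconclusive, and observed instabilities numerically.

A second mechanism is the instability of embedded eigenvalues of negative
energy, see Grillakis \cite{G2}. Tsai and Yau \cite{TY} considered small
excited states of the cubic Schr\"odinger equation with a short range potential
having two bound states. They proved that the embedded eigenvalue becomes a
pair of non-real ones, provided that a Fermi golden rule constant is nonzero.
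More general results of this kind, again under nondegeneracy hypotheses, are in
\cite{CPV,Cu}. None of them applies to \eqref{Hartree}. The potential is of long
range and has infinitely many eigenvalues, and the bound states of a neutral
atom are not small. Moreover, the equation is fixed, so the golden rule cannot
be arranged by a generic choice of the potential.

\begin{theorem}\label{th:main}
There is a finite, possibly empty, set $\mathcal F$ of excited states such that
the following holds. Let $f\notin\mathcal F$ be an excited state, with any
$n\ge2$ and any $N\in(0,2]$.

(1) $f$ has an eigenvalue $\om$ with $\Im\om>0$ and $\Re\om>|E|$.

(2) There are $\gamma,C>0$ and a solution $u$ of \eqref{radial} such that
\[
\norm{u(t)-e^{-iEt}f}_{H^1}\le Ce^{\gamma t}\quad(t\le0),\qquad
\inf_{\theta\in\R}\norm{u(0)-e^{i\theta}f}_{L^2}>0 .
\]
In particular $f$ is orbitally unstable in $H^1$, even under radial
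perturbations which preserve the charge and the energy.
\end{theorem}

A single finite set serves for all $n$ and $N$. Thus, apart from finitely many
values of $N/Z\in(0,1]$, {\it every} radial excited state is unstable. This
includes all sufficiently small $N/Z$. Also, there is an absolute constant $n_0$
such that all states with $n\ge n_0$ are unstable for {\it every} $N\le Z$. We
expect that $\mathcal F$ is empty, but we do not prove this. Non-radial states
and negative ions are not considered.

The current of a radial function is a gradient. Hence radial solutions of
\eqref{Hartree} solve the Maxwell--Schr\"odinger system in the Coulomb gauge,
with zero vector potential, and the same states are unstable for that system.

The unstable mode describes a mean field Auger process. Two particles leave the
state $f$; one falls to the lowest level and the other escapes. Since $K$ is
not small, we do not locate this mode by a perturbation expansion. We use the
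indefinite energy form, together with bounds on $f$, to show that every excited
state has an eigenvalue which is either non-real or embedded in the continuous
spectrum. An embedded eigenvalue does not radiate, and this is an analytic
condition on $f$. If it held for infinitely many states, it could be continued
along a branch of bound states down to a region of weak coupling. There it
contradicts the following statement, which is proved in the appendix.

For $\kappa\in\R$, let $v_\kappa$ be the solution of
\begin{equation}\label{vk}
v''+(2/r+\kappa)v=0,\qquad v(0)=0,\quad v'(0)=1 .
\end{equation}
Thus $v_{-1}=re^{-r}$ and $v_0=\sqrt{r/2}\,J_1(\sqrt{8r})$. The first two
positive zeros of $v_0$ are $1.835\ldots$ and $6.152\ldots$.

\begin{proposition}\label{pr:FGR}
Let $\e=0$ or $\e=1/n$ with $n\ge2$. Then
\[
\int_0^\infty v_{1-2\e^2}\;v_{-\e^2}\;G(v_{-\e^2}\,v_{-1})\,dr\ne0 .
\]
\end{proposition}

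Norms and inner products without subscripts are those of $L^2(0,\infty)$.

\section{Branches of excited states}

For a bound state $f$ we set
\[
T=\int f'^2,\qquad I=\int\frac{f^2}r,\qquad D=\int f^2G(f^2),\qquad \beta=I-E .
\]
Note that $0<G(f^2)\le G(f^2)(0)=I$. The number $\beta$ will serve as a
parameter.

\begin{theorem}\label{th:branch}
(1) For fixed $n$ and $\delta>0$, the bound states with $N\ge\delta$ form a
compact subset of $\cD$.

(2) Every bound state $f_*$, with parameter $\beta_*$, is the endpoint of a
curve of bound states $f_\beta$, $\beta_0<\beta\le\beta_*$, which have the same
$n$. Along this curve $N$ is increasing, and $N\to0$ as $\beta\to\beta_0$. The
map $\beta\mapsto f_\beta\in\cD$ is analytic near each point of
$(\beta_0,\beta_*]$. All bound states close to $f_*$ lie on its analytic
continuation.

(3) Every bound state satisfies
\begin{equation}\label{apriori}
T\le\frac{N(1-\frac N{12})^2}{n^2},\qquad
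\beta\le\frac{(N+1)(1-\frac N{12})^2}{n^2},\qquad
|E|\le\frac{(1-\frac N{12})(1-\frac N4)}{n^2}.
\end{equation}
In particular $T\le25/(18n^2)$ and $I\le\beta\le25/(12n^2)$.
\end{theorem}

\subsection{Identities for bound states}

Write \eqref{bound} as $f''+wf=0$, and define
\begin{gather*}
w=\frac2r+E-G(f^2),\qquad y=rw,\qquad \phi=\frac fr,\qquad c=f'(0),\\
q=2-\int_0^rf^2,\qquad \nu=-E+\int_r^\infty\frac{f^2}s\,ds,\qquad
g=\frac{2y-q}r .
\end{gather*}
Then $q>q_\infty:=2-N\ge0$, $\nu(0)=\beta$, and
\begin{equation}\label{basic}
w'=-\frac q{r^2},\qquad y=q-r\nu,\qquad y'=-\nu,\qquad g'=-\frac{q-rf^2}{r^2}.
\end{equation}
In particular $w$ decreases to $E$.

We have $E<0$. Otherwise $w>0$ and $f^2+f'^2/w$ is nondecreasing. Since
$f\to0$, the function $f$ would have finitely many critical points. Then $|f|$
would eventually be positive and concave, which is impossible. It follows that
$f$ and $f'$ decay exponentially. By the oscillation theorem, $E$ is the $n$-th
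eigenvalue of $H_0+G(f^2)$. Hence
\begin{equation}\label{Ebounds}
n^{-2}-I\le|E|\le n^{-2},\qquad 2/r-\beta\le w\le2/r .
\end{equation}

Introduce
\begin{gather*}
\cE=f'^2+wf^2,\qquad A=r\cE-ff',\\
B=(rf'-f)^2+ryf^2,\qquad X=\int_r^\infty sf'^2\,ds .
\end{gather*}
All four functions vanish at infinity, while $A(0)=B(0)=0$ and $\cE(0)=c^2$.
Differentiation shows that
\begin{gather}
\cE'=-q\phi^2,\qquad A'=gf^2,\qquad B'=(4y-q)f^2,\label{ident}\\
4X=\tfrac12(q^2-q_\infty^2)-r^2\cE-2rff'+f^2 .\label{Xid}
\end{gather}
These are local virial identities; the weight in the last two is the one used
in \cite{LL}.

Thus $\cE$ is positive and decreasing. So $|f'|\le c$ where $w\ge0$. Where
$w<0$, the function $|f|$ is positive, convex and decreasing, so the same bound
holds there. Hardy's inequality gives $c^2=\int q\phi^2\le8T$. Together with
\eqref{Xid} and $f^2\le\int|ff'|\le(X(0)I)^{1/2}$, we get
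\begin{equation}\label{sup}
|f'|,|\phi|\le c\le\sqrt{8T},\qquad X(0)=\frac{N(4-N)}8\le\frac12,\qquad
f^2\le\sqrt{I/2}.
\end{equation}
Next, $T=\int wf^2=2I+EN-D$, and $\int A'=0$ gives $2T=2I-D/2$. Therefore
\begin{equation}\label{virial}
I=T+\tfrac14D,\qquad D=2(T-|E|N),\qquad
\beta=\tfrac32T+\big(1-\tfrac N2\big)|E| .
\end{equation}
Since $I\le\sqrt{NT}$, we have $T\le I\le N$. Finally,
$\int B'=0$ gives $\int yf^2=N(4-N)/8$. As $y\le q-r|E|$, this implies
\begin{equation}\label{moment}
|E|\int rf^2\le\tfrac38N(4-N).
\end{equation}

\subsection{A positive supersolution}

Let $\tau=y/q$. We have $(\nu q-r\cE)'=-\nu f^2-\cE<0$, and $\nu q-r\cE$ tends to
$|E|q_\infty\ge0$. Hence $yf^2\le r\cE<\nu q$, and
$\tau'=(yf^2-\nu q)/q^2<0$. So $\tau$ decreases from $1$ to $-\infty$, and $g$
changes sign once, from positive to negative. By \eqref{ident}, $A>0$ on
$(0,\infty)$.

We shall reduce the linearization of \eqref{bound} to the scalar operator
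\[
M\zeta=-(r^2\zeta')'+\frac{2f^2}A\big[gr^2\zeta'+(q-rf^2)\zeta\big].
\]
Suppose $\zeta=Ah-g\ell$, where $\ell'=hf^2$. Then
$r^2\zeta'=Ar^2h'+(q-rf^2)\ell$, and one more differentiation gives
\begin{equation}\label{Mgen}
M\zeta=f^2\big[gr^2h'+(q-rf^2)h\big]-A\,(r^2h')'+2f\,(rf)'\,\ell .
\end{equation}

\begin{lemma}\label{le:super}
The function $\zeta_0=(4y-q)A-gB$ satisfies $\zeta_0>0$ and $M\zeta_0>0$ on
$(0,\infty)$. Moreover $\zeta_0\sim2c^2r^2$ as $r\to0$, and
$\zeta_0\ge|g|\int_r^\infty A$ for large $r$.
\end{lemma}

\myproof
Put $\varrho=(4y-q)/g=r(4\tau-1)/(2\tau-1)$, so that $B'=\varrho A'$. Since $\tau$
decreases, $\varrho'\ge(4\tau-1)/(2\tau-1)$ wherever $\tau\ne1/2$. Integration
by parts gives
\[
\zeta_0=g\int_0^r\varrho'A\quad\text{if }\tau>\tfrac12,\qquad
\zeta_0=|g|\int_r^\infty\varrho'A\quad\text{if }\tau<\tfrac14 .
\]
Both expressions are positive, and they give the stated behavior at $0$ and
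$\infty$. If $\frac14\le\tau\le\frac12$, the two terms $(4y-q)A$ and $-gB$ are
nonnegative and do not both vanish. Hence $\zeta_0>0$.

Apply \eqref{Mgen} with $h=4y-q$ and $\ell=B=rA-rff'+f^2$. Here
$h'=f^2-4\nu$ and $(r^2h')'=6rf^2+2r^2ff'-8r\nu$. We obtain
\[
M\zeta_0=8r\nu(rf'^2-ff')+f^2\big[3q^2-6r^2\cE+4rff'+2f^2\big].
\]
This is positive at the zeros of $f$. Elsewhere put $\xi=rf'/f$ and
$\Sigma=M\zeta_0/f^2$. Using \eqref{Xid} for the second line,
\begin{align}
\Sigma&=3q^2-6ryf^2+2f^2(1-\xi)(1+3\xi)+8\nu\xi(\xi-1)\label{S1}\\
&=3q_\infty^2+24X+(16\xi-4)f^2+8\nu\xi(\xi-1).\label{S2}
\end{align}
Let $k=\xi^2-\xi+ry=rA/f^2>0$. Then $r\xi'=-k$, and \eqref{S2} gives
\[
r\Sigma'=-8k\,\big[2f^2+\nu(2\xi-1)\big].
\]
Now $\Sigma\to12$ at the origin, and $\Sigma\to+\infty$ at the positive zeros of
$f$ and at infinity. It is therefore enough to prove $\Sigma>0$ at its critical
points. There $2f^2=\nu(1-2\xi)$, so $\xi<1/2$.

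Suppose $\xi\le-1/2$. Since $\xi$ decreases up to the end of the nodal interval,
integration of $sf'^2=|\xi|\,|ff'|$ gives $X>|\xi|f^2/2$. By \eqref{S2},
\[
\Sigma>(1+|\xi|)(8\nu|\xi|-4f^2)=\nu(1+|\xi|)(4|\xi|-2)\ge0 .
\]
Suppose $|\xi|<1/2$. Then $f^2<\nu$, and \eqref{S1} reads
\[
\Sigma=3q^2-6ryf^2+\nu(1-\xi)(1-7\xi-6\xi^2).
\]
We have $q^2=(y+r\nu)^2\ge4r\nu\max(y,0)$, so $3q^2-6ryf^2\ge0$. If $\xi\le0$,
the last term of $\Sigma$ is positive and we are done. If $0<\xi<1/2$, then
$f^2<\nu/2$, and $ry>\xi(1-\xi)$ because $k>0$. Hence
$3q^2-6ryf^2>9\nu\xi(1-\xi)$, and
$\Sigma>\nu(1-\xi)(1+2\xi-6\xi^2)>0$.
\myendproof

\subsection{Nondegeneracy}

Equation \eqref{bound} can be written as
\begin{equation}\label{Fmap}
F(f,\beta):=H_0f+\beta f+\big[G(f^2)-G(f^2)(0)\big]f=0 .
\end{equation}
The map $F:\cD\times\R\to L^2$ is a continuous polynomial. Its linearization in
the direction $(P,\dot\beta)$ is
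\begin{equation}\label{tangent}
P''+wP=-\dot wf,\qquad \dot w=-\dot\beta+2G(fP)(0)-2G(fP).
\end{equation}
The corresponding variations of $E$ and $N$ are $\dot E=\dot w(\infty)$ and
$\dot N=2(f,P)$.

\begin{lemma}\label{le:nondeg}
Let $P\in\cD$ be a real solution of \eqref{tangent}. If $\dot\beta=0$, then
$P=0$. If $\dot\beta>0$, then $\dot N>0$.
\end{lemma}

\myproof
Let $m=\int_0^rfP$ and $\ell=f'P-fP'$. Then $r^2\dot w'=2m$ and
$\ell'=\dot wf^2$. The scaling symmetry gives a conserved quantity,
\[
\Omega=2\big[(rf)'P'-(rf)''P\big]-2gm-(q-rf^2)\dot w .
\]
Indeed $(rf)'''+w(rf)'=-gf$ and $(q-rf^2)'=-2f(rf)'$, so $\Omega'=0$. Its values
at $0$ and at $\infty$ give
\begin{equation}\label{Omega}
\Omega=2\dot\beta=2|E|\dot N-q_\infty\dot E .
\end{equation}
Set $\zeta=A\dot w-g\ell$. Since
$AP-(rf)'\ell=f[(rf)'P'-(rf)''P]$, formula \eqref{Mgen} becomes
\[
M\zeta=-\Omega f^2=-2\dot\beta f^2\le0 .
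\]
As $r\to0$ we have $\zeta=-\frac13\dot\beta c^2r^2+o(r^2)$, so
$\zeta/\zeta_0\to-\dot\beta/6\le0$. For large $r$, integration by parts gives
$\zeta=|g|\int_r^\infty(\dot w/g)'A$. Since $g\to2E$ and $(\dot w/g)'\to0$, Lemma
\ref{le:super} shows that $\zeta/\zeta_0\to0$ at infinity. At a positive maximum
of $\zeta/\zeta_0$ we would have $M\zeta\ge(\zeta/\zeta_0)M\zeta_0>0$. Hence
$\zeta\le0$.

Now $(\ell/A)'=\zeta f^2/A^2$. The quotient $\ell/A$ tends to $0$ at the origin,
and to $\dot E/(2E)$ at infinity. Thus $\dot E\ge0$, and \eqref{Omega} gives
$\dot N>0$ when $\dot\beta>0$. When $\dot\beta=0$, the argument also applies to
$-P$, so $\zeta=0$. Then successively $\ell=0$, $\dot w=0$, $m=0$ and $P=0$.
\myendproof

\subsection{Proof of Theorem \ref{th:branch}}

Let $f_j$ be bound states with the same $n$ and with $N_j\ge\delta$. They are
bounded in $\cD$, by $T\le N$ and \eqref{bound}. Along a subsequence,
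$f_j\to f$ locally uniformly, $E_j\to E\le0$, and $G(f_j^2)\to G(f^2)$ locally
uniformly. Suppose $E=0$. Then $f=0$, because bound states have $E<0$. So
$w_j\to2/r$ locally uniformly. Since $v_0$ has infinitely many zeros, the number
of zeros of $f_j$ tends to infinity, a contradiction. Thus $E<0$, the $f_j$ decay
exponentially with uniform constants, and $f_j\to f$ in $\cD$. The limit $E$ is
still the $n$-th eigenvalue. This proves (1).

The operator $\partial_fF$ is a compact perturbation of $H$, so it is Fredholm of
index zero. By Lemma \ref{le:nondeg} it is invertible. The analytic implicit
function theorem gives a locally unique curve $f_\beta$. On it $n$ is constant,
and $dN/d\beta>0$ wherever $N\le2$. We continue the curve towards smaller
$\beta$, so that $N\le2$ is preserved. Since $\beta>0$, part (1) shows that the
continuation ends only when $N\to0$. This proves (2).

To prove (3), use $N$ as the parameter on this curve. The energy
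$T-2I+D/2$ equals $-T$ by \eqref{virial}, and its derivative with respect to $N$
is $E$. Hence $dT/dN=|E|\le n^{-2}$, and so $T\le N/n^2$. By Jensen's inequality
and \eqref{moment},
\[
D\ge\iint\frac{f^2(r)f^2(s)}{r+s}\,dr\,ds\ge\frac{N^3}{2\int rf^2}
\ge\frac{4N^2|E|}{3(4-N)} .
\]
With \eqref{virial} this gives $T\ge|E|N(12-N)/(12-3N)$, that is,
\[
\frac d{dN}\log T\le\frac1N-\frac2{12-N}.
\]
Integration from $N=0$ proves the bound on $T$, and then the bound on $|E|$. The
bound on $\beta$ follows from $\beta\le(N+1)T/N$, which is a consequence of
\eqref{virial}.
\myendproof

\section{Linear analysis for the Auger mode}

From now on $f$ is an excited state. Put
\[
z_0=E^2\quad\text{if }n=2,\qquad z_0=\tfrac13\quad\text{if }n\ge3 .
\]
In both cases $z_0\ge E^2$. The essential spectrum of $H$ is $[|E|,\infty)$, so a
real eigenvalue $\om>\sqrt{z_0}$ is embedded.

\begin{theorem}\label{th:linear}
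(1) Every excited state has an eigenvalue $\om$ with $\Re\om>0$, $\Im\om\ge0$
and $\Re(\om^2)>z_0$.

(2) Only finitely many excited states have a real eigenvalue $\om>\sqrt{z_0}$.
\end{theorem}

We take for $\mathcal F$ the finite set in (2). Theorem \ref{th:main} (1) then
follows at once.

\subsection{Estimates on the coupling}

Let $-\la_1<\dots<-\la_{n-1}$ be the negative eigenvalues of $H$, with normalized
eigenfunctions $\chi_j$. We write $\la=\la_1$ and $\chi=\chi_1>0$. Since
$H_0\le H\le H_0+\beta$,
\begin{equation}\label{lam}
1-\beta\le\la\le1,\qquad \la_j\le\tfrac14\quad(j\ge2).
\end{equation}
Define $SP=r^{-1}\int_0^rfP$. Then $G(fP)=\int_r^\infty s^{-1}SP\,ds$ and
$K=S^*S$. The square of the Hilbert--Schmidt norm of $S$ is $I$. The coupling is
measured by
\[
\Gamma(z)=2\sum_{j=1}^{n-1}\frac{\la_j^3\norm{S\chi_j}^2}{|\la_j^2-z|^2}
\ \le\ \frac{2I}{\mathop{\rm dist}(z,[0,1])^2},
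\]
with $\Gamma=+\infty$ at the points $\la_j^2$. Let $a$ be the first positive zero
of $f$, and $Q=\int_0^af^2$.

\begin{lemma}\label{le:size}
(1) If $n=2$, then $\Gamma(z)<1$ for $\Re z\le z_0$. If $n\ge3$, then
$\Gamma(z)<1$ for $\Re z=z_0$.

(2) If $n\ge3$, then $1.835\le a\le2$, $I\le\beta\le0.232$, $Q\le0.063$ and
$|f|\le0.6$. Moreover $|\phi|\le0.1$ on $[a,\infty)$.
\end{lemma}

\myproof
By \eqref{Ebounds} and Sturm comparison, $a\ge1.835$, and the second zero $b$ of
$f$, if there is one, satisfies $b\ge6.15$. Also $Q\le a^2T/\pi^2$.

We begin with (2). By \eqref{apriori}, $\beta\le25/108$ and $T\le25/162$.
Comparison with $v_{-1/4}=r(1-r/2)e^{-r/2}$ gives $a\le2$. The bounds on $Q$ and
$|f|$ follow, the latter from \eqref{sup}.

Let $\sigma=f'(a)^2$. Since $y\le q$,
\[
a\sigma=A(a)=\int_0^agf^2\le\int_0^awf^2=\int_0^af'^2 .
\]
For $r\ge a$ we have $w\le l^2:=1.09$. By comparison,
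$|f'|\ge\sqrt\sigma\cos l(r-a)$ for $0\le l(r-a)\le\pi/2$. Hence
$\sigma(a+\pi/(4l))\le T$, and $\sigma\le0.06$.

On $(a,b)$ put $t=\log(r/a)$. The function $v=|\phi|$ satisfies
\[
v_{tt}+v_t+r^2w\,v=0,\qquad v(0)=0,\quad v_t(0)=\sqrt\sigma .
\]
Here $r^2w\ge r(2-\beta r)\ge2.88$ for $a\le r\le6$. The solution with the
constant coefficient $2.88$ is
$\bar v=\sqrt\sigma\,e^{-t/2}\sin(\alpha t)/\alpha$, where $\alpha^2=2.63$. Its
first maximum is at $t_0=\alpha^{-1}\arctan2\alpha=0.784\ldots$, which corresponds
to $r<4.4$. Comparison of logarithmic derivatives gives $v\le\bar v$ on $[0,t_0]$
and $v_t(t_0)\le0$. Since $v_t/v=\xi-1$ is decreasing, $v$ decreases on the rest
of the interval. Thus $\phi^2\le\sigma e^{-t_0}/2.88<0.01$ on $(a,b)$. For $r\ge b$
we have $f^2\le X(0)\log(r/b)$, and so $\phi^2\le1/(4eb^2)<0.01$. This proves (2).

We next claim that, for all $n\ge2$,
\begin{equation}\label{sQ}
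\norm{S\chi}^2\le Q .
\end{equation}
Let $m=\int_0^rf\chi=(f\chi'-f'\chi)/\la$. It vanishes at $0$ and $\infty$. Its
critical points are the zeros of $f$, where $\la|m|=\sqrt\cE\,\chi$. We show that
$|m|\le m(a)$. This is clear if $n=2$. If $n\ge3$, let $\kappa^2=\la+|E|$, so that
$0.76<\kappa^2<1$, and let $h=re^{-\kappa r}$. Then
\[
(\chi'h-\chi h')'=\big[rG(f^2)-2+2\kappa\big]\chi h/r .
\]
The bracket is increasing, and the Wronskian vanishes at $0$ and $\infty$. So the
Wronskian is nonpositive, and $\chi$ decreases for $r\ge1/\kappa$. As $1/\kappa<a$
and $\cE$ decreases, we again get $|m|\le m(a)$.

By the Schwarz inequality it follows that $m(r)^2\le Q\int_0^r\chi^2$ for all $r$.
Hence $\norm{S\chi}^2\le Q\int\chi^2/r$. The virial identity
$2\norm{\chi'}^2=\int q\chi^2/r$ gives
$\norm{\chi'}^2\le\int\chi^2/r\le\norm{\chi'}$. So $\int\chi^2/r\le1$, and
\eqref{sQ} follows.

For $\Re z\le z_0$, the term $j=1$ of $\Gamma$ is thus at most
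$2\la^3Q/(\la^2-z_0)^2$, which decreases in $\la$. If $n=2$, then $\beta\le25/48$.
The power series \eqref{series} gives $v_{-25/48}(2.3)=-0.010\ldots<0$, so $a<2.3$.
From \eqref{apriori} and \eqref{lam} we obtain the following bounds.
\[
\begin{array}{l|c|c|c|c}
&\la\ge&Q\le&z_0\le&2\la^3Q/(\la^2-z_0)^2\le\\ \hline
n=2,\ N\le4/3&0.539&0.142&1/16&0.86\\
n=2,\ N\ge4/3&0.479&0.187&(4/27)^2&0.96\\
n\ge3&0.768&0.063&1/3&0.87
\end{array}
\]
If $n\ge3$ and $\Re z=1/3$, the terms $j\ge2$ add at most
$2\cdot4^{-3}I/(\frac13-\frac1{16})^2<0.1$. This proves (1).
\myendproof

\subsection{Existence of an eigenvalue}

We work in the space $f^\perp\subset L^2$, on which $H$ is invertible. By Hardy's
inequality and \eqref{sup}, $S^*$ maps $L^2$ boundedly into $H^1_0$. Hence
$R=S|H|^{1/2}$ extends to a bounded operator. Let $J=\mathop{\rm sgn}H$ and
\[
\cA=H^2+2JR^*R .
\]
Since $S$ is compact, $R^*R$ is compact relative to $H^2$. In particular, the
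non-real eigenvalues of $\cA$ are isolated.

With $Y=V-U$, the system \eqref{eig} reads
\begin{equation}\label{PY}
HY=-\om P,\qquad (H+2K)P=-\om Y .
\end{equation}
If $\om\ne0$, then $P\ne0$ and $P\perp f$. Moreover $x=|H|^{-1/2}P$ satisfies
$\cA x=\om^2x$. Conversely, such an $x$ gives $P$, and then $Y$ by the second
equation. So $\om\ne0$ is an eigenvalue of $f$ exactly when $\om^2$ is an
eigenvalue of $\cA$. If $\om$, $U$ and $V$ are real, then
\begin{equation}\label{type}
(x,Jx)=(P,H^{-1}P)=\om^{-1}\big(\norm U^2-\norm V^2\big).
\end{equation}

We use a dissipative regularization, a classical device in spaces with an
indefinite metric \cite{AI}. For $\delta\ge0$ and $0\le s\le1$ let
\[
\cA_{s,\delta}=H^2-i\delta J+2sJR^*R .
\]
If $\cA_{s,\delta}x=zx$, the inner product with $Jx$ gives
\begin{equation}\label{pair}
\Im z\,(x,Jx)=-\delta\norm x^2,\qquad
\Re z\,(x,Jx)=\norm{Hx_+}^2-\sum_j\la_j^2|x_j|^2+2s\norm{Rx}^2 .
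\end{equation}
Here $x_j=(\chi_j,x)$, and $x_+$ is the component of $x$ in the positive spectral
subspace of $H$. Also
\begin{equation}\label{comp}
(\la_j^2+i\delta-z)\,x_j=2s\la_j^{1/2}(S\chi_j,Rx).
\end{equation}

\begin{lemma}\label{le:cone}
Let $\cA_{s,\delta}x=zx$ with $x\ne0$. Suppose that $(x,Jx)=0$, or that
$(x,Jx)<0$ and $\Re z\ge0$. Then $\Gamma(z-i\delta)\ge1$. In particular,
$\Gamma(z)\ge1$ for every non-real eigenvalue $z$ of $\cA$.
\end{lemma}

\myproof
Let $\Lambda=\sum\la_j^2|x_j|^2$. It is positive because $(x,Jx)\le0$. By
\eqref{pair}, $2s\norm{Rx}^2\le\Lambda$. If $\Gamma(z-i\delta)$ is finite, then
\eqref{comp} gives
\[
\Lambda\le2s^2\norm{Rx}^2\,\Gamma(z-i\delta)\le\Lambda\,\Gamma(z-i\delta).
\]
For the last statement, note that $(x,Jx)=0$ by \eqref{pair}.
\myendproof

We now prove Theorem \ref{th:linear} (1). Fix $\delta>0$. In the half plane
$\Im z>-\delta$, the spectrum of $\cA_{s,\delta}$ consists of isolated eigenvalues
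of finite multiplicity. By \eqref{pair}, none of them is real, and $(x,Jx)<0$ for
those with $\Im z>0$.

Consider the quadrant $\{\Re z>z_0,\ \Im z>0\}$. By Lemmas \ref{le:size} and
\ref{le:cone}, there is no eigenvalue on its boundary, and the eigenvalues inside
it are bounded uniformly in $s$ and $\delta\le1$. Their total multiplicity is
therefore independent of $s$. For $s=0$ the quadrant contains $\la^2+i\delta$. So
it contains an eigenvalue $z_\delta$ of $\cA_{1,\delta}$, with a unit eigenvector
$x_\delta$.

Let $\delta\to0$ along a sequence such that $z_\delta\to z$ and $x_\delta\to x$
weakly in the domain of $H^2$. Then $\cA x=zx$. The limit $x$ is not zero, since
$\sum_j|(\chi_j,x_\delta)|^2\ge1/2$. We have $\Im z\ge0$, $\Re z\ge z_0$ and
$\Gamma(z)\ge1$. Hence $\Re z>z_0$, and $\om=\sqrt z$ is the required eigenvalue.

\subsection{Non-radiating eigenvalues}

Let $L^2_\eta=e^{-\eta r}L^2$ and $\cD_\eta=e^{-\eta r}\cD$ for $\eta>0$. The
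operator $\cJ h=\int_r^\infty h$ has norm at most $1/\eta$ on $L^2_\eta$. Put
$\widetilde KP=-\phi\,\cJ^2(\phi P)$. If $P\in L^2_\eta$ and $P\perp f$, then
\[
r\,G(fP)=-\cJ^2(\phi P),\qquad KP=\widetilde KP .
\]
Define $L(\om):\cD_\eta^2\to(L^2_\eta)^2$ by
\[
L(\om)(U,V)=\big((H-\om)U+\widetilde KP,\ (H+\om)V+\widetilde KP\big),
\qquad P=U+V .
\]
For $\Re\om>0$ let $\kappa_\pm=\Re\sqrt{|E|\pm\om}$, so that
$0\le\kappa_-<\kappa_+$.

Let $\kappa_-<\eta<\kappa_+$. After conjugation by $e^{\eta r}$, the operator
$L(\om)$ is a compact perturbation of the pair of Dirichlet operators
$-(\partial_r-\eta)^2+|E|\mp\om$. Their symbols have no real zeros. Hence $L(\om)$
is Fredholm, and its index does not depend on $\eta$ in this interval. As $\eta$
increases, the kernel can only shrink and the cokernel can only grow. So the
kernel does not depend on $\eta$ either.

\begin{definition}
A number $\om$ with $\Re\om>0$ is a non-radiating eigenvalue if $L(\om)$ has a
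nontrivial kernel for $\kappa_-<\eta<\kappa_+$.
\end{definition}

An element of this kernel satisfies $HY=-\om P$. So $P\perp f$, and it solves
\eqref{eig}.

\begin{lemma}\label{le:dark}
Every real eigenvalue $\om>|E|$ is non-radiating, and its eigenfunctions satisfy
\begin{equation}\label{Ubound}
|U|\le(\om-|E|)^{-1/2}\,\cJ|KP| .
\end{equation}
The non-radiating eigenvalues are bounded uniformly over all excited states.
\end{lemma}

\myproof
We have $U''+(w+\om)U=KP$, and $w+\om$ decreases to $\om-|E|>0$. Let
$\rho^2=|U|^2+|U'|^2/(w+\om)$. Then
$\rho'\ge-|KP|/\sqrt{w+\om}$ and $\rho(\infty)=0$. This proves \eqref{Ubound},
with $\rho$ in place of $|U|$. Now $KP$ decays exponentially, because $f$ does.
So $U$ decays exponentially. The same holds for $V$, since $-\om$ lies below the
essential spectrum of $H$. As $\kappa_-=0$, the eigenvalue is non-radiating.

The non-real ones are bounded by Lemma \ref{le:cone}. Suppose $\om\ge25$ is real,
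and take $\eta=1$. In the norm of $L^2_1$ we have
$\norm{KP}\le c^2\norm P\le3\norm P$. Also $\norm U\le\frac14\norm{KP}$ by
\eqref{Ubound}, and $\norm V\le\frac1{23}\norm{KP}$ because
$\Re\,e^r(H+\om)e^{-r}=H+\om-1\ge23$. These inequalities force $U=V=0$.
\myendproof

The next lemma gives a curve which non-radiating eigenvalues cannot cross. Let
$\mu\in(0,|E|]$ be the distance from $0$ to the rest of the spectrum of $H$, and
put
\[
z_1=\mu^2/4\quad\text{if }n=2,\qquad z_1=\tfrac13\quad\text{if }n\ge3 .
\]
Then $0<z_1\le z_0$, and $z_1$ is continuous along the branches of Theorem
\ref{th:branch}.

\begin{lemma}\label{le:barrier}
There is no non-radiating eigenvalue with $\Re(\om^2)=z_1$.
\end{lemma}

\myproof
Non-real ones are excluded by Lemmas \ref{le:size} and \ref{le:cone}. It remains
to consider $\om=\sqrt{z_1}$.

Let $n=2$. By \eqref{pair} and \eqref{comp},
\[
(x_+,(H^2-z_1)x_+)+2\norm{Rx}^2=(\la^2-z_1)|x_1|^2
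\le2\Gamma(z_1)\norm{Rx}^2 .
\]
Since $\Gamma(z_1)<1$ and $z_1<\mu^2$, we get $x_+=0$, $Rx=0$ and $x_1=0$.

Let $n\ge3$, so that $\om=1/\sqrt3$. Take a real eigenfunction. We shall prove
$\norm U<\norm V$. By \eqref{type} and Lemma \ref{le:cone} this gives
$\Gamma(1/3)\ge1$, which contradicts Lemma \ref{le:size}.

Write $W=G(fP)$. Since $\om-|E|\ge\om-\frac19>(0.68)^2$, Lemma \ref{le:size} and
\eqref{Ubound} show that on $[a,\infty)$
\begin{equation}\label{Volt}
|rW|\le0.1\,\cJ^2|P|,\qquad |U|\le\tfrac1{68}\,\cJ^3(|U|+|V|).
\end{equation}
Let $p=0.6$ and $h=(r-1)e^{-pr}$. As $\kappa_+>0.7$, both $U$ and $V$ are
$O(e^{-0.7r})$. Fix $r_0\ge a$ and let $C_0=\sup_{r\ge r_0}|V|/h$. Note that
\[
\cJ^jh=p^{-j}(r-1+j/p)e^{-pr},\qquad (68p^3)^{-1}<0.069 .
\]
Iteration of \eqref{Volt} gives, for $r\ge r_0$,
\[
|U|\le C_0e^{-pr}\sum_{j\ge1}(0.069)^j(r-1+5j)
\le C_0e^{-pr}\big[0.075(r-1)+0.4\big].
\]
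Consequently
\begin{equation}\label{rW}
|rW|\le C_0h\Big(0.3+\frac{1.11}{r-1}\Big),\qquad r\ge r_0 .
\end{equation}

Suppose that $C_0>0$ is attained at a point $r>r_0$. We may assume $V=C_0h$ there.
At this point $(H+\om)V\ge C_0(H+\om)h$, while $(H+\om)V=-\phi\,rW$. By
\eqref{rW} and $w\le2/r$,
\[
\om-p^2-\frac2r+\frac{2p}{r-1}\le0.03+\frac{0.111}{r-1}.
\]
This is impossible, since $\om-p^2-0.03>0.18$ and
\[
\frac2r-\frac{1.089}{r-1}\le\big(\sqrt2-\sqrt{1.089}\,\big)^2<0.14
\qquad(r>1).
\]
Thus $C_0=|V(r_0)|/h(r_0)$. As $r_0$ was arbitrary, \eqref{rW} holds on
$[a,\infty)$ with $|V|$ in place of $C_0h$. With $|f|\le\min(0.1r,0.6)$ we obtain
$|rfW|\le0.32|V|$ on $[a,\infty)$.

On $(0,a)$ we use $rW^2\le\norm{SP}^2\le I\norm P^2$. Altogether,
\begin{equation}\label{rfW}
\norm{rfW}^2\le(0.32)^2\norm V^2+aQI\norm P^2
\le0.103\norm V^2+0.03\norm P^2 .
\end{equation}
Finally, multiply $(H-\om)U=-fW$ by $2rU'$ and integrate. By \eqref{basic},
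\[
\norm{U'}^2+\int(\om-\nu)U^2=-2(U',rfW)\le\norm{U'}^2+\norm{rfW}^2 .
\]
Since $\om-\nu\ge\om-\beta>0.34$, we have $0.34\norm U^2\le\norm{rfW}^2$. If
$\norm V\le\norm U$, the right side of \eqref{rfW} is at most $0.223\norm U^2$,
and then $U=V=0$. Hence $\norm U<\norm V$.
\myendproof

\subsection{Nonexistence of non-radiating eigenvalues at weak coupling}

The quantity $I$ is small if $N$ is small, and also if $n$ is large and $N$ is
arbitrary. We treat both limits together. As in \cite{TY}, the obstruction to an
embedded eigenvalue is a golden rule amplitude.

\begin{lemma}\label{le:weak}
There is $I_0>0$ such that an excited state with $I<I_0$ has no non-radiating
eigenvalue with $\Re(\om^2)\ge z_1$.
\end{lemma}

\myproof
Suppose $f_j$ and $\om_j$ are counterexamples with $I_j\to0$. Along a subsequence
either $n_j=n$ is constant or $n_j\to\infty$. Put $\e=1/n$ or $\e=0$ accordingly.
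By \eqref{Ebounds}, the potentials $w_j-2/r$ converge uniformly to $-\e^2$. By
\eqref{sup}, $c_j^2\le8I_j\to0$. The functions $\phi_j/c_j$ are bounded by $1$ and
converge pointwise to $\phi_0=v_{-\e^2}/r$. In particular
$\widetilde K_j=O(c_j^2)$ on each $L^2_\eta$.

By Lemma \ref{le:dark} we may assume $\om_j\to\om_0$. If $n=2$, then
$\mu_j\to\frac14-\frac19$, so $\Re(\om_0^2)>0$. In the other cases
$\Re(\om_0^2)\ge1/3$. Thus $\Re\om_0>0$, and we can fix $\eta$ strictly between
the limits of $\kappa_-$ and $\kappa_+$. The operators $L_j(\om_j)$ converge in
norm to the Fredholm operator
\[
(H_0+\e^2-\om_0)\oplus(H_0+\e^2+\om_0).
\]
So normalized elements $(U_j,V_j)$ of their kernels converge in $\cD^2_\eta$,
along a subsequence, to a nonzero element $(U_0,V_0)$ of its kernel.

Since $\eta>\kappa_-$, the operator $H_0+\e^2-\om_0$ is injective on $\cD_\eta$.
Hence $U_0=0$, $V_0$ is an eigenfunction of $H_0$, and $\om_0=k^{-2}-\e^2$ for
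some integer $k\ge1$. The lower bounds on $\om_0$ force $k=1$. After multiplying
by a constant, $V_0=v_{-1}$.

An injective Fredholm operator is bounded below. The equation
$(H_j-\om_j)U_j=-\widetilde K_jP_j$ thus shows that $U_j/c_j^2$ is bounded in
$\cD_\eta$. A weak limit $U_*$ satisfies
\[
(H_0-1+2\e^2)U_*=\phi_0\,\cJ^2(\phi_0v_{-1})
=-v_{-\e^2}\,G(v_{-\e^2}v_{-1}).
\]
Here we used $\int v_{-\e^2}v_{-1}=0$. We integrate against the bounded function
$v_{1-2\e^2}$. The left side gives zero, contrary to Proposition \ref{pr:FGR}.
\myendproof

\subsection{Proof of Theorem \ref{th:linear} (2)}

Suppose there are infinitely many distinct excited states $f_j$ with real
eigenvalues $\om_j>\sqrt{z_0}$. These eigenvalues are non-radiating by Lemma
\ref{le:dark}, so $I_j\ge I_0$ by Lemma \ref{le:weak}. Therefore $N_j\ge I_0$, and
$n_j$ is bounded by \eqref{apriori}. By Theorem \ref{th:branch} and Lemma
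\ref{le:dark} we may assume that $f_j\to f_*$ and $\om_j\to\om_*$. We may also
assume $f_j=f_{\beta_j}$ with $\beta_j\ne\beta_*$, where $f_\beta$ is the branch
through $f_*$. Choose $\beta_1\in(\beta_0,\beta_*)$ so that $I<I_0$ at $\beta_1$.

Let $\beta'\in[\beta_1,\beta_*]$ and $\Re\om'>0$. For a suitable fixed $\eta$, the
operators $L$ of the states $f_\beta$ extend to a holomorphic Fredholm family
$L(\om,\beta)$ near $(\om',\beta')\in\C^2$. By Lyapunov--Schmidt reduction,
$L(\om,\beta)$ fails to be injective exactly when a holomorphic matrix does. So
the set $\mathcal Z$ where this happens is analytic near $(\om',\beta')$. As in
\S3.3, its germ does not depend on $\eta$.

The slice $\beta=\beta'$ of $\mathcal Z$ contains no open set, because the
non-real eigenvalues of $\cA$ are isolated. Being analytic, this slice is
discrete. Suppose now that $(\om',\beta')$ is a non-isolated point of
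$\mathcal Z$. Then $\mathcal Z$ contains a complex curve through this point, on
which $\beta$ is not constant. By the open mapping theorem, for every $\beta$
close to $\beta'$ there is $\om$ close to $\om'$ such that $(\om,\beta)$ is again
a non-isolated point of $\mathcal Z$.

Let $\mathcal B$ be the set of $\beta\in[\beta_1,\beta_*]$ for which there is a
non-isolated point $(\om,\beta)\in\mathcal Z$ with $\Re\om>0$ and
$\Re(\om^2)\ge z_1$. By Lemma \ref{le:barrier} the last inequality is always
strict. The preceding paragraph thus shows that $\mathcal B$ is relatively open.
It is also closed. Indeed, the numbers $\om$ are bounded by Lemma \ref{le:dark},
their real parts are at least $\min\sqrt{z_1}>0$, and a limit of non-isolated
points of $\mathcal Z$ is a non-isolated point of $\mathcal Z$.

The sequence $(\om_j,\beta_j)$ shows that $\beta_*\in\mathcal B$. Hence
$\beta_1\in\mathcal B$, which contradicts Lemma \ref{le:weak}.
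\myendproof

\section{Solutions leaving the excited states}

In this section we derive Theorem \ref{th:main} (2) from part (1), by the
Lyapunov--Perron method. With $u=e^{-iEt}(f+v)$, equation \eqref{radial} becomes
$\partial_tv=\cL v+\mathcal N(v)$, where
\begin{align*}
\cL v&=-i\big[Hv+K(v+\bar v)\big],\\
\mathcal N(v)&=-i\big[G(|v|^2)(f+v)+2G(f\Re v)\,v\big].
\end{align*}
Hardy's inequality gives
$\norm{G(v_1v_2)}_{W^{1,\infty}}\le C\norm{v_1}_{H^1}\norm{v_2}_{H^1}$. Hence, on
the unit ball of $H^1_0$,
\begin{equation}\label{Nlip}
\norm{\mathcal N(v_1)-\mathcal N(v_2)}_{H^1}
\le C\big(\norm{v_1}_{H^1}+\norm{v_2}_{H^1}\big)\norm{v_1-v_2}_{H^1}.
\end{equation}

The group $e^{-itH}$ is isometric for an equivalent norm on $H^1_0$, and $K$ is
compact on $H^1_0$. By Duhamel's formula, $e^{\cL}-e^{-iH}$ is compact. After
complexification, the spectrum of $e^\cL$ outside the unit disk thus consists of
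isolated eigenvalues of finite multiplicity. They have the form $e^{-i\om}$, where
$\om$ is an eigenvalue of $f$. By Theorem \ref{th:main} (1), the spectral radius
is $e^\gamma$ with $\gamma>0$. Therefore $f$ has an eigenvalue $\om$ with
$\Im\om=\gamma$, and
\begin{equation}\label{group}
\norm{e^{t\cL}}_{H^1\to H^1}\le Ce^{3\gamma t/2},\qquad t\ge0 .
\end{equation}

Let $(U,V)$ be a corresponding eigenfunction. Recall that $P\ne0$ and $P\perp f$.
We choose its phase so that $\Re P\ne0$. Let
$v_*(t)=Ue^{-i\om t}+\overline{Ve^{-i\om t}}$, and consider
\[
v(t)=v_*(t)+\int_{-\infty}^te^{(t-s)\cL}\mathcal N(v(s))\,ds,\qquad t\le t_0 .
\]
Let $C_1=\norm U_{H^1}+\norm V_{H^1}$. Take $t_0$ sufficiently negative. By
\eqref{Nlip} and \eqref{group}, the right side is a contraction on the set of
continuous functions with $\sup_{t\le t_0}e^{-\gamma t}\norm{v(t)}_{H^1}\le2C_1$.
The fixed point satisfies $\norm{v(t)-v_*(t)}_{H^1}\le Ce^{2\gamma t}$.

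Choose $t_j\to-\infty$ with $e^{-it_j\Re\om}=1$. Then
$\Re v_*(t_j)=e^{\gamma t_j}\Re P$, which is orthogonal to $f$. Hence the distance
in $L^2$ from $u(t_j)$ to $\C f$ is at least
$e^{\gamma t_j}\norm{\Re P}-Ce^{2\gamma t_j}$. This is positive for large $j$. A
time translation and a constant phase rotation give the solution in Theorem
\ref{th:main} (2).

By the conservation laws, $u$ has the charge and the energy of $f$. The data
$e^{iEt}u(t)$ converge to $f$ in $H^1$ as $t\to-\infty$, and the solutions with
these data all reach the same positive distance from the orbit of $f$. So $f$ is
orbitally unstable, and Theorem \ref{th:main} is proved.
\myendproof

\noindent{\bf Remark.} By time reversal, $\overline{u(-t)}$ is a non-stationary
solution which converges exponentially to $e^{-iEt}f$ as $t\to+\infty$.

\section{Appendix: The golden rule for hydrogen}

Here we prove Proposition \ref{pr:FGR}. Two numerical values of Coulomb functions
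are used in this paper, one in Lemma \ref{le:size} and one below. Both come from
the everywhere convergent series
\begin{equation}\label{series}
v_\kappa=\sum_{j\ge0}a_jr^{j+1},\qquad
(j+1)(j+2)a_{j+1}=-2a_j-\kappa a_{j-1},\quad a_0=1,\ a_{-1}=0 .
\end{equation}

In this appendix we write $f=v_{-\e^2}$, $\chi=re^{-r}$, $U=v_{1-2\e^2}$ and
$\om=1-\e^2$. Let
\[
m=\int_0^rf\chi=\frac{f\chi'-f'\chi}\om,\qquad
\widetilde m=\int_0^rfU=\frac{f'U-fU'}\om .
\]
Then $G(f\chi)=\int_r^\infty m\,s^{-2}\,ds$, and the integral in the proposition is
\[
\mathcal I=\int_0^\infty Uf\,G(f\chi)\,dr
=\int_0^\infty\frac{m\,\widetilde m}{r^2}\,dr .
\]

\medskip\noindent{\bf The case $\e=1/2$.} Here $f=r(1-r/2)e^{-r/2}$ and
$m=\frac13r^3e^{-3r/2}$. So
\[
f\,G(f\chi)=\tfrac2{27}\big(2r+2r^2-\tfrac32r^3\big)e^{-2r}.
\]
Let $M_j=\int Ur^je^{-2r}\,dr$. Testing the equation for $U$ against
$r^{j+1}e^{-2r}$ gives
\[
\tfrac92M_{j+1}=(4j+2)M_j-j(j+1)M_{j-1},\qquad j\ge0 .
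\]
Thus $M_0\ne0$, since otherwise the Laplace transform of $U$ would vanish to
infinite order at $2$. Moreover $M_1=\frac49M_0$, $M_2=\frac4{27}M_0$ and
$M_3=-\frac{64}{243}M_0$. Hence
$\mathcal I=\frac2{27}\cdot\frac{128}{81}M_0\ne0$.

\medskip\noindent{\bf The case $\e\le1/3$.} We show that the integrand is positive
up to $r=4.7$, and that the rest of the integral is small.

{\it Step 1: the interval $(0,5/4)$.} Let $h=r-r^2+r^3/6$. On $(0,5/4]$ we have
$h>0$ and $h''+(2/r+1)h=r^2(r-4)/6<0$. By Sturm comparison, $v_\kappa\ge h$ there
for every $\kappa\le1$. This applies to $f$, $\chi$ and $U$. Therefore
\begin{equation}\label{mainpart}
\int_0^{5/4}\frac{m\,\widetilde m}{r^2}\,dr
\ge\int_0^{5/4}\Big(\frac1r\int_0^rh^2\Big)^2dr>0.0017 .
\end{equation}
The energy $e_\kappa=v_\kappa'^2+(2/r+\kappa)v_\kappa^2$ satisfies $e_\kappa(0)=1$
and $e_\kappa'=-2v_\kappa^2/r^2$. So, for $\kappa\le1$,
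\begin{equation}\label{energy}
e_\kappa(r)\le1-2\int_0^{5/4}\frac{h^2}{s^2}\,ds<0.262,\qquad r\ge5/4 .
\end{equation}

{\it Step 2: signs on $(0,4.7]$.} The first two positive zeros of $f$ satisfy
$a\le2$ and $b\ge6.15$, and $|f|$ is concave between them. Hence
\begin{equation}\label{logder}
-\frac1{1.45}\le\frac{f'}f(4.7)\le\frac1{2.7}.
\end{equation}
The function $m$ increases on $(0,a)$ and decreases on $(a,4.7)$. At $4.7$ we have
$f<0$ and $\chi'/\chi=-37/47<f'/f$. Thus $m(4.7)>0$, and $m>0$ on $(0,4.7]$.

The function $v_1$ has no zero in $(0,5/4]$, and its later zeros are at least
$\pi/\sqrt{2.6}>1.9$ apart. By \eqref{series}, $v_1(3.7)=-0.053\ldots<0$. So $v_1$
has exactly one zero in $(0,3.7]$. By comparison, the first two positive zeros of
$U$ satisfy $r_1<a$ and $r_2>3.7$.

Now $\widetilde m$ increases on $(0,r_1)$, decreases on $(r_1,a)$, and increases
on $(a,\min(r_2,4.7))$. Also $\om\widetilde m(a)=f'(a)U(a)>0$. If $r_2\ge4.7$,
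this shows $\widetilde m>0$ on $(0,4.7]$.

Suppose $r_2<4.7$. For $r\ge3.7$ we have $2/r+1<(5/4)^2$. So $U>0$ on
$(r_2,4.7]$, and
\[
\frac{U'}U(4.7)\ge\frac54\cot\frac54>0.41>\frac{f'}f(4.7)
\]
by \eqref{logder}. This means that $\widetilde m(4.7)>0$. Since $\widetilde m$
decreases on $(r_2,4.7)$, it is again positive on $(0,4.7]$.

{\it Step 3: the tail.} On $[4.7,13]$ we have
$r^2(2/r-\e^2)\ge r(2-r/9)>6.9$. The Schwarz inequality and \eqref{energy} give
\begin{align*}
\frac{\om|m|}{r^2}&=e^{-r}\,\frac{|(r-1)f+rf'|}{r^2}
\le e^{-r}\sqrt{0.262}\,\Big[\frac{(1-1/r)^2}{6.9}+\frac1{r^2}\Big]^{1/2}
\le e^{-r}\sqrt{\frac{0.262}{6.9}},\\
\om|\widetilde m|&=|f'U-fU'|\le\frac{0.262\,r}{\sqrt{6.9}} .
\end{align*}
Since $\om\ge8/9$,
\[
\int_{4.7}^{13}\frac{|m\,\widetilde m|}{r^2}\,dr
\le\frac{81}{64}\cdot\frac{(0.262)^{3/2}}{6.9}\cdot5.7\,e^{-4.7}<0.0013 .
\]
As in \eqref{sup}, $|f'|,|U'|\le1$ and $|f|,|U|\le r$ everywhere. For $r\ge13$ this
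gives $|m|\le\int_r^\infty s^2e^{-s}\,ds\le1.2\,r^2e^{-r}$ and
$|\widetilde m|\le\frac94r$. So $(13,\infty)$ contributes at most
$2.7\cdot14\,e^{-13}<0.0001$ in absolute value.

Together with \eqref{mainpart} and Step 2, we conclude that
$\mathcal I>0.0017-0.0014>0$.
\myendproof

\end{document}
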